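\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hei}{\mathbb H}
\newcommand{\eucl}{g_{\mathrm{eucl}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}

\title{Conformal volume and Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conformal volume of a closed $n$-manifold of nonnegative
Ricci curvature, or of a finite quotient of such a manifold, is bounded in
terms of $n$ only. This contains Agol's conjecture on elliptic orbifolds.
When $\Ric\geq-(n-1)$, the bound is linear in the volume. The proof builds
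an isometric embedding whose volume is controlled under all homotheties, by
treating the thin parts of the manifold one degree of thinness at a time.
The same construction gives bi-Lipschitz embeddings of non-collapsed balls
into Hilbert space. We also show that such embeddings are lost under
collapse, and that the conformal volume is not controlled by the conformal
spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold, and let
$\lambda_k(M,g)$ be the $k$-th positive eigenvalue of its Laplacian. To
extend J.~Hersch's estimate on the $2$-sphere \cite{he70}, P.~Li and
S.-T.~Yau \cite{ly82} introduced the conformal volume
\begin{equation}\label{i:vc}
V_c(M,[g])=\inf_{m,\ \varphi:M\to S^m}\ \sup_{\gamma\in G_m}
\Vol(\gamma\circ\varphi(M)).
\end{equation}
Here $\varphi$ is a conformal immersion, $G_m$ is the M\"obius group of
$S^m$, and volumes are counted with multiplicity. One then has
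(\cite{ly82}, \cite{esi86})
\begin{equation}\label{i:ly}
\lambda_1(M,g)\Vol(M,g)^{2/n}\leq nV_c(M,[g])^{2/n}.
\end{equation}
The conformal volume is at least $\omega_n=\Vol(S^n)$, with equality only
for the round sphere \cite{pe15}. Upper bounds are harder to find. On a
surface they come from branched coverings of $S^2$. In higher dimension,
$V_c$ is known for manifolds minimally immersed in a sphere by their first
eigenfunctions \cite{esi86}, and P.~Jammes showed in \cite{ja08} that every
manifold carries \emph{some} conformal class whose conformal volume is
bounded in terms of~$n$.

The problem of a uniform bound for \emph{given} conformal classes appeared
in I.~Agol's work on arithmetic reflection groups \cite{ag06}. He
conjectured that the conformal volume of an elliptic orbifold $S^n/\Gamma$
is bounded in terms of $n$ alone. The finiteness theorem that motivated the
conjecture was later proved without it \cite{absw08}.

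Conformal bounds for eigenvalues can also be obtained by a second method,
due to N.~Korevaar \cite{ko93}. It uses Ricci curvature in place of
immersions, and it led A.~Hassannezhad to the following statement.

\begin{theo}[\cite{ha11}]\label{i:ha}
If $\Ric_g\geq-(n-1)\kappa^2$, then every metric $\tilde g\in[g]$ satisfies
$\lambda_k(M,\tilde g)\Vol(M,\tilde g)^{2/n}\leq
A_n\kappa^2\Vol(M,g)^{2/n}+B_nk^{2/n}$.
\end{theo}

Our purpose is to show that this hypothesis bounds the conformal volume
itself. In this article, an \emph{orbifold} is a quotient $X=M/\Gamma$ of a
closed connected Riemannian manifold by a finite group of isometries. This
includes closed manifolds and all compact orbifolds of constant curvature.
The regular part $X_{\mathrm{reg}}$ is the image of the points with trivial
stabilizer. A map on $X$ is called a conformal (resp.\ isometric) immersion
if it is Lipschitz and restricts to a smooth conformal (resp.\ isometric)
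immersion of $X_{\mathrm{reg}}$. This gives a meaning to \eqref{i:vc}.
Agol allows piecewise conformal maps; ours have the single piece
$X_{\mathrm{reg}}$.

\begin{theo}\label{i:th1}
For every $n\geq2$ there is a constant $C_n$ with the following property.
Let $(X^n,g)$ be an orbifold with $\Ric\geq-(n-1)\kappa^2$, $\kappa\geq0$.
Then
\begin{equation}\label{i:eq1}
V_c(X,[g])\leq C_n\bigl(1+\kappa^n\Vol(X,g)\bigr).
\end{equation}
Moreover, there is an isometric embedding $\varphi$ of $X$ in some $\R^m$
such that, for all $a\in\R^m$ and $r>0$,
\begin{equation}\label{i:eq2}
\Vol\{x\in X:|\varphi(x)-a|\leq r\}\leq
C_n\bigl(1+\kappa^n\Vol(X,g)\bigr)r^n.
\end{equation}
\end{theo}

\begin{cor}[Agol's conjecture]\label{i:agol}
Every finite subgroup $\Gamma$ of $\mathrm O(n+1)$ satisfies
$V_c(S^n/\Gamma)\leq C_n$.
\end{cor}

\begin{rema}
No assumption is made on the sectional curvature, the diameter or the
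injectivity radius. For $\kappa=0$, inequality \eqref{i:eq2} is, up to a
constant, Bishop's inequality for extrinsic balls. We obtain neither the
best value of $C_n$ nor a bound on $m$.
\end{rema}

\begin{rema}
The dependence on the volume in \eqref{i:eq1} is optimal. Indeed, there are
sequences of closed hyperbolic manifolds whose volume tends to infinity and
whose $\lambda_1$ stays bounded below, for instance congruence coverings
\cite{bs91}. By \eqref{i:ly} and \eqref{i:eq1}, their conformal volume is
comparable to their volume.
\end{rema}

In Korevaar's method, curvature serves only to bound the volume of balls
and their covering numbers. These two bounds are not enough for
Theorem~\ref{i:th1}, and inequality \eqref{i:ly} has no converse:

\begin{theo}\label{i:th2}
There are closed $4$-manifolds $(M_N,g_N)$, $N\geq1$, and a constant $C$
such that:
\begin{enumerate}
\item every ball of radius $r$ in $M_N$ has volume at most $Cr^4$ and is
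covered by $C$ balls of radius $r/2$;
\item $\lambda_k(M_N,g)\Vol(M_N,g)^{1/2}\leq Ck^{1/2}$ for all $g\in[g_N]$
and $k\geq1$;
\item $V_c(M_N,[g_N])\to+\infty$.
\end{enumerate}
\end{theo}

The first step in the proof of Theorem~\ref{i:th1} comes from Jammes's construction by
thin handles \cite{ja08,ja14}. He reduces the M\"obius group to the
homotheties of $\R^m$, as we do, and then builds an embedding piece by piece, adding
dimensions when needed. Each new handle is made so thin that its volume is
small at all scales larger than its width. Here the metric is imposed, so
we cannot choose the widths. We let the metric supply the pieces: we sort
the balls by their thinness $\Vol B(x,r)/r^n$, and we give each degree of
thinness its own factor in the target. A thin ball has little volume, so it
may be strongly compressed without violating \eqref{i:eq2}. This is what
makes the sum over all the factors converge.

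The construction also applies to bi-Lipschitz embeddings. Write $c_2(Y)$
for the infimum of the distortions of the embeddings of a metric space $Y$
into a Hilbert space. S.~Eriksson-Bique \cite{eb18} obtained uniform
Euclidean embeddings for flat and elliptic orbifolds, and for balls in
manifolds of bounded sectional curvature. V.~Zolotov \cite{zo19} extended
them to Alexandrov spaces. Under a lower Ricci bound, T.~Colding and
A.~Naber \cite{cn13} embedded the almost regular subsets of non-collapsed
limits. We remove the regularity assumption, and we show that
non-collapsing is needed.

\begin{theo}\label{i:th3}
\leavevmode
\begin{enumerate}
\item If $M^n$ is complete, $\Ric\geq-(n-1)$ and $\Vol B(p,1)\geq v_0$, then
$$c_2(B(p,1))\leq C_n\sqrt{\log(2+1/v_0)}.$$
\item There is $n_0$ such that, for all $n\geq n_0$ and $0<\tau<1/4$, some
complete metric on $\R^n$ with $\Ric>0$ satisfies
$c_2(B(0,R))\geq c(\log R)^\tau$ for some $c>0$ and all large $R$.
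\end{enumerate}
\end{theo}

\begin{rema}
The number $c_2(Y)$ is the supremum of $c_2$ over the finite subsets of
$Y$. So by (1), the balls of a non-collapsed Ricci limit, singular set
included, embed in Hilbert space. After rescaling, so does every complete
manifold with $\Ric\geq0$ and Euclidean volume growth. By (2), the exponent
$1/2$ of the logarithm cannot be replaced by a number less than $1/4$. We
do not know the best exponent, nor whether a target of bounded dimension
would suffice.
\end{rema}

\begin{rema}
Corollary~\ref{i:agol} could also be approached through the embeddings of
\cite{eb18}, which we do not use. Part (2) above shows that they have no
analogue for Ricci curvature.
\end{rema}

A.~El~Soufi and S.~Ilias \cite{esi92} bounded the second eigenvalue of
$\Delta+V$ by $n(V_c/\Vol)^{2/n}+\overline V$, where $\overline V$ is the
mean of $V$. Theorem~\ref{i:th1} therefore gives:

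\begin{cor}
Let $(M^n,g)$ be a closed manifold conformal to one of nonnegative Ricci
curvature. For every $V\in C^\infty(M)$, the second eigenvalue of
$\Delta+V$ is at most $n(C_n/\Vol(M,g))^{2/n}+\overline V$.
\end{cor}

In Section~\ref{s:red} we reduce Theorem~\ref{i:th1} to the existence of an
embedding which separates points well enough. Section~\ref{s:thin}
constructs such an embedding in a Hilbert space and proves the first part
of Theorem~\ref{i:th3}. We then make it smooth and isometric, first for
manifolds in Section~\ref{s:man}, then for orbifolds in
Section~\ref{s:orb}. The last section contains the two counterexamples.

\section{Conformal volume and volume of balls}\label{s:red}

\subsection{Action of homotheties}
Let $b_n$ be the volume of the unit ball of $\R^n$. As in \cite{ja14}, we
read the M\"obius group through the stereographic projection.

\begin{lem}\label{r:hom}
Let $\varphi:X^n\to\R^m$ be an isometric immersion such that
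$\Vol\{|\varphi-a|\leq r\}\leq\Theta b_nr^n$ for all $a$ and $r$. Then
$V_c(X,[g])\leq\Theta\omega_n$.
\end{lem}

\begin{proof}
Up to an isometry of $S^m=\R^m\cup\{\infty\}$, an element $\gamma$ of $G_m$
has the form $u\mapsto(u-a)/t$ with $t>0$. Hence
$$\Vol(\gamma\circ\varphi(X))=
\int_X\Bigl(\frac{2t}{t^2+|\varphi-a|^2}\Bigr)^ndv_g.$$
The integrand is a decreasing function of $|\varphi-a|$. Integrating over
its superlevel sets, we bound the integral by
$\Theta\int_{\R^n}\bigl(\frac{2t}{t^2+|u|^2}\bigr)^ndu=\Theta\omega_n$.
\end{proof}

\subsection{Thinness of balls}
From here to the end of Section~\ref{s:orb}, $X$ is an orbifold or a
complete connected manifold, of dimension $n\geq1$, with
$\Ric\geq-(n-1)\kappa^2$. We write $d$ for its distance, $\mu$ for its
volume measure and $B(x,r)$ for its closed balls. Set
$$v(r)=b_nr^ne^{(n-1)\kappa r},\qquad
\theta(x,r)=\frac{\mu(B(x,r))}{v(r)}.$$
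A ball is thin when $\theta$ is small. For $A\subset X$ compact and
$0<t\leq1$, let $A_{x,t}$ be the compact set of points $w$ for which some
$z\in A$ satisfies $d(x,w)=t\,d(x,z)$ and $d(w,z)=(1-t)d(x,z)$. The
following form of the Bishop--Gromov inequality is our only use of
curvature.

\begin{lem}\label{r:bg}
We have $\theta\leq1$. If $0<r\leq R$ and $A\subset B(x,R)$ is compact, then
\begin{equation}\label{r:mcp}
\frac{\mu(A_{x,r/R})}{v(r)}\geq\frac{\mu(A)}{v(R)}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $X$ is a manifold, and put $t=r/R$. The logarithmic
derivative of $\sinh(u)/u$ is at most $1$, so $\theta\leq1$ follows from
Bishop's inequality. Off the cut locus, the map
$\exp_x\xi\mapsto\exp_xt\xi$ is injective. By volume comparison, its
Jacobian is at least
$$t\Bigl(\frac{\sinh\kappa t|\xi|}{\sinh\kappa|\xi|}\Bigr)^{n-1}\geq
t^ne^{-(n-1)\kappa(1-t)R}=\frac{v(r)}{v(R)},$$
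where the left side is $t^n$ if $\kappa=0$. This gives \eqref{r:mcp}.

Now let $\pi:M\to X=M/\Gamma$ be the projection. Choose $\tilde x$ above
$x$, with stabilizer $\Gamma_{\tilde x}$, and put
$D=\{z\in M:d(\tilde x,z)=d(x,\pi z)\}$. The translates of $D$ cover $M$
and overlap only along bisectors of pairs of distinct points. Such a
bisector is a null set: off the two cut loci it is a hypersurface, since
the two distance functions have different gradients along it. Therefore
$\Vol(D\cap\pi^{-1}E)=|\Gamma_{\tilde x}|\,\mu(E)$ for every Borel set
$E\subset X$, and in particular $\theta\leq1$. A minimizing geodesic from
$\tilde x$ to a point of $D$ stays in $D$ and projects to a minimizing
geodesic. So \eqref{r:mcp} follows from the same inequality for
$D\cap\pi^{-1}A$ in $M$.
\end{proof}

Taking $A=B(x,R)$, we see that $\theta(x,\cdot)$ is nonincreasing. We now
fix a scale $R_0\in(0,\infty)$ with $\kappa R_0\leq2$, and an exponent
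$\alpha>0$. Until the end of Section~\ref{s:orb}, the letters $c$ and $C$
denote positive constants which depend only on $n$, and on $\alpha$ where
it occurs. Thus
\begin{equation}\label{r:doub}
\mu(B(x,R))\leq C(R/r)^n\mu(B(x,r))\qquad\text{for }0<r\leq R\leq10R_0.
\end{equation}
For $x\neq y$ and $d=d(x,y)$, put
$$\ell(x,y)=\begin{cases}\theta(x,d)^\alpha\,d&\text{if }d\leq R_0,\\
R_0&\text{if }d>R_0.\end{cases}$$
The next three sections prove the following result.

\begin{theo}\label{r:th}
If $X$ is an orbifold, there is an isometric embedding $\varphi:X\to\R^m$
such that $|\varphi(x)-\varphi(y)|\geq c\,\ell(x,y)$ for all $x\neq y$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{i:th1} from Theorem~\ref{r:th}]
Take $\alpha=1/n$. Take $R_0=1/\kappa$ if $\kappa>0$, and $R_0$ larger than
the diameter if $\kappa=0$. We may assume that the compact set
$E=\{|\varphi-a|\leq r\}$ has diameter $d>0$. Choose $x,y\in E$ with
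$d(x,y)=d$. Then $\ell(x,y)\leq Cr$. If $d\leq R_0$, we get
$$\mu(E)\leq\mu(B(x,d))\leq C\theta(x,d)d^n=C\ell(x,y)^n\leq Cr^n.$$
If $d>R_0$, then $\kappa>0$ and $1\leq C\kappa r$, so
$\mu(E)\leq\mu(X)\leq C\kappa^n\mu(X)r^n$. This proves \eqref{i:eq2}, and
\eqref{i:eq1} follows from Lemma~\ref{r:hom}.
\end{proof}

\section{Embedding the thin parts}\label{s:thin}

\subsection{Embedding at one scale}
As in \cite{cn13}, we use distance functions to map into $L^2(X,\mu)$. For
$0<R\leq R_0$, set
$$\Psi(x,R):z\longmapsto\frac{(R-d(x,z))_+}{\mu(B(z,R))^{1/2}},$$
and set $\Psi(x,0)=0$. By \eqref{r:doub},
\begin{equation}\label{t:comp}
c\,\mu(B(x,R))\leq\mu(B(z,R))\leq C\mu(B(x,R))\qquad\text{for }z\in B(x,R).
\end{equation}

\begin{lem}\label{t:lip}
For $x,y\in X$ and $R,R'\in[0,R_0]$, we have
$$\|\Psi(x,R)-\Psi(y,R')\|\leq C\bigl(d(x,y)+|R-R'|\bigr).$$
\end{lem}

\begin{proof}
By \eqref{t:comp}, $\int_{B(x,R)}\mu(B(z,R))^{-1}d\mu(z)\leq C$. This gives
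$\|\Psi(x,R)\|\leq CR$ and $\|\Psi(x,R)-\Psi(y,R)\|\leq Cd(x,y)$. It
remains to treat $x=y$ and $R<R'$. If $R'\geq2R$, the bound on the norms is
enough. Otherwise
$$1\leq\frac{\mu(B(z,R'))}{\mu(B(z,R))}\leq\frac{v(R')}{v(R)}
\leq1+C\frac{R'-R}R.$$
So $|\Psi(x,R')-\Psi(x,R)|$ is at most $C(R'-R)\mu(B(z,R'))^{-1/2}$ at a
point $z\in B(x,R')$, and it vanishes elsewhere.
\end{proof}

The main point is that $\Psi(\cdot,R)$ separates points much closer than
$R$, provided the thinness hardly changes between the two scales. We adapt
an observation of G.~Perelman \cite{pe94}: when little volume is lost, many
long minimizing geodesics from $x$ pass near any given nearby point.

\begin{lem}\label{t:sep}
There is $\varepsilon=\varepsilon(n)\in(0,1/2)$ such that the following
holds for $d=d(x,y)>0$ and $0<R\leq R_0$.
\begin{enumerate}
\item If $R\leq2d$, then $\|\Psi(x,R)-\Psi(y,R)\|\geq cR$.
\item If $R>2d$ and $\theta(x,R)\geq(1-\varepsilon)\theta(x,2d)$, then
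$\|\Psi(x,R)-\Psi(y,R)\|\geq cd$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $z\in B(x,R/8)$ we have $d(y,z)\geq3R/8$, so the numerators of
$\Psi(x,R)$ and $\Psi(y,R)$ differ by at least $R/4$. We conclude by
\eqref{r:doub} and \eqref{t:comp}.

(2) Let $U=B(y,d/5)$. Since $U\subset B(x,2d)\subset B(y,3d)$, inequality
\eqref{r:doub} provides $\varepsilon(n)\in(0,1/2)$ such that
$\mu(U)\geq2\varepsilon\mu(B(x,2d))$. Put
$$E=\{z\in B(x,R):d(y,z)<d(x,z)-d/2\},\qquad A=B(x,R)\setminus E.$$
The set $A$ is compact. If a minimizing geodesic from $x$ to $z\in B(x,R)$
contains a point $w\in U$, then
$$d(y,z)\leq d(y,w)+d(x,z)-d(x,w)\leq d(x,z)-3d/5,$$
so that $z\in E$. Hence $A_{x,2d/R}\subset B(x,2d)\setminus U$, and
\eqref{r:mcp} gives $\mu(A)/v(R)\leq(1-2\varepsilon)\theta(x,2d)$. It
follows that
$$\frac{\mu(E)}{v(R)}\geq\theta(x,R)-(1-2\varepsilon)\theta(x,2d)
\geq\varepsilon\theta(x,2d)\geq\varepsilon\theta(x,R),$$
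that is, $\mu(E)\geq\varepsilon\mu(B(x,R))$. On $E$ the two numerators
differ by more than $d/2$, and we conclude by \eqref{t:comp}.
\end{proof}

\subsection{Degrees of thinness}
Summing the maps $\Psi(\cdot,R)$ over all dyadic $R$ would destroy the
Lipschitz bound. We use one map for each degree of thinness, at a scale
which varies with the point. Indexing scales by a volume is the principle
of the measured descent of \cite{klmn05}; here the index is the ratio
$\theta$.

Put $q=\sqrt{1-\varepsilon}$. For $j\geq2$, define
$$r_j(x)=\min\Bigl(R_0,\ \inf\bigl\{\rho+d(x,z):z\in X,\ \rho>0,\
\theta(z,\rho)<q^j\bigr\}\Bigr),$$
with $\inf\emptyset=+\infty$. This function is $1$-Lipschitz, and it plays
the role of the width of a handle. Set
$$F_1(x)=\Psi(x,R_0),\qquad
F_j(x)=\bigl(\Psi(x,r_j(x)),\,r_j(x)\bigr)\in L^2(X)\oplus\R
\quad(j\geq2).$$
By Lemma~\ref{t:lip}, each $F_j$ is $C$-Lipschitz and bounded by $CR_0$.

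\begin{prop}\label{t:prop}
Suppose that $0<d=d(x,y)\leq R_0$, and let $j\geq2$ be the integer such
that $q^{j-1}<\theta(x,2d)\leq q^{j-2}$. Then $\|F_j(x)-F_j(y)\|\geq cd$.
\end{prop}

\begin{proof}
Put $r=2d$ and $R=r_j(x)$. We first show that $R$ is not much smaller than
$d$. Choose $\eta=\eta(n)\in(0,1/2)$ with $(1+\eta)^ne^{4n\eta}\leq1/q$.
Suppose that $\theta(z,\rho)<q^j$ and $\rho+d(x,z)\leq\eta r$. Then
$B(x,r)\subset B(z,(1+\eta)r)$, and since $\kappa r\leq4$,
$$\theta(x,r)\leq\frac{v((1+\eta)r)}{v(r)}\,\theta(z,(1+\eta)r)
\leq\frac{\theta(z,\rho)}q<q^{j-1}.$$
This contradicts the choice of $j$. Hence $R\geq\min(R_0,\eta r)=2\eta d$.

Next, taking $z=x$ in the definition of $r_j$, we see that
$\theta(x,\rho)\geq q^j$ for all $\rho<R$. Letting $\rho$ tend to $R$, we
get $\theta(x,R)\geq q^j\geq(1-\varepsilon)\theta(x,2d)$. So one of the two
cases of Lemma~\ref{t:sep} applies, and in both of them
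$\|\Psi(x,R)-\Psi(y,R)\|\geq cd$. Finally, by Lemma~\ref{t:lip},
\begin{align*}
\|\Psi(x,R)-\Psi(y,R)\|
&\leq\|\Psi(x,r_j(x))-\Psi(y,r_j(y))\|+C|r_j(x)-r_j(y)|\\
&\leq C\|F_j(x)-F_j(y)\|.\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{t:cor}
There is a $1$-Lipschitz map $F$ from $X$ to a Hilbert space such that
$\|F(x)-F(y)\|\geq c\,\ell(x,y)$ for all $x\neq y$.
\end{cor}

\begin{proof}
The orthogonal sum $\bigoplus_{j\geq1}q^{\alpha j}F_j$ is well defined and
$C$-Lipschitz. Let $F$ be this sum divided by $C$. If $d=d(x,y)>R_0$, apply
Lemma~\ref{t:sep}(1) to $F_1$. Otherwise apply Proposition~\ref{t:prop},
noting that $q^j\geq q^2\theta(x,2d)\geq c\,\theta(x,d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:th3}(1)]
Take $\kappa=1$ and $R_0=2$. Distinct points $x,y\in B(p,1)$ satisfy
$d\leq2$ and $\theta(x,2d)\geq\theta(x,4)\geq v_0/v(4)$. The integer $j$ of
Proposition~\ref{t:prop} is therefore bounded by an integer
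$J\leq C\log(2+1/v_0)$. The map $(F_2,\dots,F_J)$ is $C\sqrt J$-Lipschitz,
and it sends $x$ and $y$ to points at distance at least $cd$.
\end{proof}

\section{Conformal volume of manifolds}\label{s:man}

We must now replace $F$ by a smooth isometric map to a space of finite
dimension. Adding coordinates to a map can only increase the distances
between images. So we may treat large distances, small distances and the
isometry condition separately. We use Nash's theorem \cite{na56}: every
smooth Riemannian manifold, compact or not, has a smooth isometric
immersion in some Euclidean space.

\begin{lem}\label{m:large}
Let $X=M/\Gamma$ be an orbifold and $\delta>0$. There is a $2$-Lipschitz
map $\Phi_1:X\to\R^m$, whose lift to $M$ is smooth, such that
$|\Phi_1(x)-\Phi_1(y)|\geq c\,\ell(x,y)$ whenever $d(x,y)\geq\delta$. The
constant $c$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Since $X$ is compact, $\ell$ has a positive lower bound on the pairs with
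$d(x,y)\geq\delta$. It is thus enough to approximate $F$ uniformly by such
maps. The set $F(X)$ is compact, so an orthogonal projection onto a
suitable finite-dimensional subspace moves it as little as we wish. Lift
the projected map to $M$, extend it to a small tubular neighbourhood of $M$
in a Euclidean space by the nearest point projection, mollify it, and
restrict it to $M$. As the mollification parameter tends to $0$, these maps
converge uniformly, and the upper limit of their Lipschitz constants for
$g$ is at most $1$. It remains to average over $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{r:th} when $X$ is a manifold]
Let $\Phi_0$ be a smooth isometric immersion of $X$. By compactness, there
is $\delta>0$ such that
$$|\Phi_0(x)-\Phi_0(y)|\geq d(x,y)/2\geq\ell(x,y)/2
\qquad\text{for }0<d(x,y)\leq\delta.$$
Take $\Phi_1$ from Lemma~\ref{m:large} and put
$\Phi=\frac15(\Phi_0,\Phi_1)$. This map is $\frac12$-Lipschitz, so
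$g-\Phi^*\eucl$ is a smooth Riemannian metric. If $u$ is an isometric
immersion of that metric, then $\varphi=(\Phi,u)$ has the required
properties.
\end{proof}

\section{Conformal volume of orbifolds}\label{s:orb}

Near a singular point, a map with a smooth lift does not separate close
points well enough. But an orbifold is locally modelled on a cone over an
elliptic orbifold of lower dimension. We therefore prove
Theorem~\ref{r:th} by induction on $n$, with $\alpha$ fixed.

\begin{lem}\label{o:loc}
Suppose that $n=1$, or that Theorem~\ref{r:th} holds in dimension $n-1$.
Then every point $p$ of $X^n$ has an open neighbourhood $U$ with a
$C$-Lipschitz map $\phi:U\to\R^m$, smooth on the regular part, such that
$|\phi(x)-\phi(y)|\geq c\,\theta(x,d)^\alpha d$ for all $x,y\in U$ with
$d=d(x,y)>0$.
\end{lem}

\begin{proof}
Let $\Gamma_p\subset\mathrm O(n)$ be the isotropy group. The exponential
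map identifies a small ball about the apex of $Z=\R^n/\Gamma_p$ with a ball
about $p$. It is a diffeomorphism between the regular parts, and it changes
distances and volumes by a factor at most $2$. By \eqref{r:doub}, on a
smaller ball it changes $\theta(x,d)$ by a bounded factor. So it is enough
to construct $\phi$ on $Z$. If $\Gamma_p$ is trivial or $n=1$, then $Z$ is
$\R^n$ or a half-line, and we take the inclusion.

Otherwise, $Z$ is the cone over $Y=S^{n-1}/\Gamma_p$, and
$Z_{\mathrm{reg}}=(0,\infty)\times Y_{\mathrm{reg}}$. Let $\varphi_Y$ be
given by Theorem~\ref{r:th} with $\kappa=0$ and $R_0=4$, and translated so
that $|\varphi_Y|\leq\pi$. Define $\phi(r\xi)=(r\varphi_Y(\xi),r)$ for
$r\geq0$ and $\xi\in Y$. Let $x=r\xi$, $y=s\zeta$ and
$\sigma=d_Y(\xi,\zeta)\leq\pi$. The law of cosines gives
\begin{equation}\label{o:cone}
\max(|r-s|,\,r\sigma/\pi)\leq d\leq|r-s|+r\sigma.
\end{equation}
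Also, $|\phi(x)-\phi(y)|$ is comparable, with absolute constants, to
$$|r-s|+r|\varphi_Y(\xi)-\varphi_Y(\zeta)|.$$
Hence $\phi$ is $C$-Lipschitz, and the lower bound holds when
$|r-s|\geq d/2$.

Suppose that $|r-s|<d/2$, so that $r\sigma/\pi\leq d\leq2r\sigma$. By
\eqref{o:cone}, every point $t\xi'$ of $B(x,d)$ satisfies
$|t-r|\leq d\leq2\pi r$ and $d_Y(\xi,\xi')\leq2\pi\sigma$. Thus
$$\mu(B(x,d))\leq Cd\,r^{n-1}\mu_Y(B(\xi,2\pi\sigma))
\leq Cd\,(r\sigma)^{n-1}\theta_Y(\xi,\sigma),$$
which gives $\theta(x,d)\leq C\theta_Y(\xi,\sigma)$. We conclude that
$$r|\varphi_Y(\xi)-\varphi_Y(\zeta)|\geq
c\,\theta_Y(\xi,\sigma)^\alpha r\sigma\geq c\,\theta(x,d)^\alpha d.\qedhere$$
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{r:th}]
By compactness, there is $\delta\leq R_0/10$ such that every ball of radius
$4\delta$ lies in one of the open sets of Lemma~\ref{o:loc}. Let $(x_i)$ be
a maximal $\delta$-separated set, and let $\phi_i$ be the map given by the
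lemma on $B(x_i,4\delta)$. Choose $C/\delta$-Lipschitz functions
$\chi_i:X\to[0,1]$ with smooth lifts, equal to $1$ on $B(x_i,2\delta)$ and
supported in $B(x_i,3\delta)$. Set
$$\Phi_0=\bigl(\chi_i\cdot(\phi_i-\phi_i(x_i))\bigr)_i.$$
Each component is $C$-Lipschitz, and by \eqref{r:doub} a point lies in at
most $C$ of the supports. So $\Phi_0$ is $C$-Lipschitz. Two points at
distance at most $\delta$ lie in a common ball $B(x_i,2\delta)$, and
therefore satisfy $|\Phi_0(x)-\Phi_0(y)|\geq c\,\ell(x,y)$.

Take $\Phi_1$ from Lemma~\ref{m:large}, and put $\Phi=c(\Phi_0,\Phi_1)$,
with $c$ so small that $\Phi$ is $\frac12$-Lipschitz. Let $u$ be an
isometric immersion of the manifold $(X_{\mathrm{reg}},g-\Phi^*\eucl)$. Then
$\varphi=(\Phi,u)$ is smooth and isometric on $X_{\mathrm{reg}}$.

It remains to extend $\varphi$ to $X$. A minimizing geodesic between
regular points stays in $X_{\mathrm{reg}}$. Indeed, suppose that
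$\gamma\neq1$ fixes an interior point of its lift. Applying $\gamma$ beyond
that point gives another shortest path between the two orbits. This path
has no corner, so $\gamma$ fixes the whole geodesic, a contradiction. Hence
$\varphi$ is $1$-Lipschitz on the dense set $X_{\mathrm{reg}}$, and it
extends to $X$. The extension has $\Phi$ as its first component, so it
satisfies the lower bound and is injective.
\end{proof}

\section{Large conformal volume and large distortion}\label{s:ex}

Both examples use the Heisenberg group $\Hei$, which is $\R^3$ with the law
$$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy').$$
The left-invariant fields $E_1=\partial_x$ and
$E_2=\partial_y+x\partial_z$ satisfy $[E_1,E_2]=\partial_z$. The dilations
$\delta_N(x,y,z)=(Nx,Ny,N^2z)$ are automorphisms. The central element
$\mathbf c_z=(0,0,z)$ is a commutator, hence a product of four elements
$\exp(\pm\sqrt{|z|}E_i)$, and
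$(x,y,z)=\exp(yE_2)\exp(xE_1)\mathbf c_z$.

The centre of $\Hei$ is a classical obstruction to embeddings \cite{se96}.
We use a quantitative form of this fact, due to \cite{ant13} and
\cite{ln14}, and include its proof.

\begin{lem}\label{e:vert}
Let $u$ be a Lipschitz map with values in a Hilbert space. Assume that $u$
is defined on $\Hei$ and has compact support, or that it is defined on
$\delta_N(\Z^3)\backslash\Hei$. Then
$$\int_0^\infty\|u(\cdot\,\mathbf c_z)-u\|_{L^2}^2\,\frac{dz}{z^2}\leq
\pi\bigl(\|E_1u\|_{L^2}^2+\|E_2u\|_{L^2}^2\bigr).$$
\end{lem}

\begin{proof}
We may assume that $u$ is scalar and smooth. Take the Fourier transform, or
series, in the variable $z$. The component $u_\lambda$ of frequency
$\lambda$ satisfies
$$|\lambda|\,\|u_\lambda\|^2=|\langle[E_1,E_2]u_\lambda,u_\lambda\rangle|
\leq\|E_1u_\lambda\|^2+\|E_2u_\lambda\|^2.$$
Since $\int_0^\infty|e^{i\lambda z}-1|^2z^{-2}dz=\pi|\lambda|$, the lemma
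follows from Plancherel's formula.
\end{proof}

\subsection{Proof of Theorem~\ref{i:th2}}
Give the group $G=\Hei\times\R/\Z$ the left-invariant metric
$dx^2+dy^2+(dz-x\,dy)^2+ds^2$. Let $M_N=\delta_N(\Z^3)\backslash G$. Its
volume is $N^4$. For every $r>0$, the balls of radius $r$ in $G$ have
volume comparable to $r^4$. This gives (1) for $G$, and therefore for its
quotients.

Point (2) follows by Korevaar's method, in the form of
\cite[Theorem~1.1]{gny04}. Under the covering condition in (1), for every
finite non-atomic measure $\nu$ and every $l$, that theorem provides $l$
annuli $\{r_i\leq d(x_i,\cdot)<R_i\}$ of measure at least $c\,\nu(M_N)/l$,
whose doubles $\{r_i/2\leq d(x_i,\cdot)<2R_i\}$ are disjoint. The constant
$c$ depends only on the covering constant. Apply it to the volume measure
$\nu$ of $g\in[g_N]$ with $l=2k+2$, and keep $k+1$ annuli whose doubles
have measure at most $\nu(M_N)/k$. By (1), the usual cut-off functions of
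these annuli satisfy $\int|du_i|^4\leq C$, and this integral is conformally
invariant. By H\"older's inequality, their Rayleigh quotients for $g$ are
at most $C(k/\nu(M_N))^{1/2}$.

We now prove (3). Fix $\Theta$, and let $\varphi:M_N\to S^m\subset\R^{m+1}$
be a conformal immersion whose M\"obius images all have volume at most
$\Theta$. We must show that $N$ is bounded in terms of $\Theta$. By
Hersch's lemma (\cite{he70}, \cite{ly82}), we may assume that $\varphi$ has
mean zero. Write $\varphi^*\eucl=\rho^2g_N$, and let $\langle\cdot\rangle$
denote the mean over $M_N$. Thus $\langle\rho^4\rangle\leq\Theta/N^4$. For
$a\in S^m$ and $t>0$ we have
\begin{equation}\label{e:dens}
\int_{\{|\varphi-a|\leq t\}}\rho^4\leq\Theta(4t)^4.
\end{equation}
This is clear if $t\geq1$. If $t<1$, put $b=(1-t)a$ and use a M\"obius map
with conformal factor $(1-|b|^2)/|\cdot-\,b|^2$. This factor is at least
$1/(4t)$ within distance $t$ of $a$.

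\emph{The function $\rho$ is not too small.}
The group $G$ acts on $M_N$ on the right, preserving the volume. For
$\zeta\in G$, put $e(\zeta)=\langle|\varphi(\cdot\,\zeta)-\varphi|\rangle$.
This function is subadditive, and $e(\exp tE)\leq|t|\langle\rho\rangle$ for
every left-invariant unit field $E$. Hence $e\leq7N\langle\rho\rangle$ on
$D=[0,N)^2\times[0,N^2)\times\R/\Z$. The set $D$ is a fundamental domain
for every conjugate of $\delta_N(\Z^3)$. So for each $p\in M_N$, the map
$\zeta\mapsto p\zeta$ is a volume-preserving bijection from $D$ to $M_N$.
Since $|\varphi|=1$ and $\langle\varphi\rangle=0$, the mean of $e$ over $D$
is at least $1$. Therefore $\langle N\rho\rangle\geq1/7$. By H\"older's
inequality, the set $S=\{N\rho\geq1/14\}$ occupies a proportion at least
$\sigma=(14^4\Theta)^{-1/3}$ of $M_N$.

\emph{At some scale, the centre is compressed.}
Let $A(T)=\frac1T\int_0^Te(\mathbf c_z)\,dz$. By the Cauchy--Schwarz
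inequality, Fubini's theorem and Lemma~\ref{e:vert},
$$\int_0^\infty A(T)^2\frac{dT}{T^2}\leq
\frac12\int_0^\infty e(\mathbf c_z)^2\frac{dz}{z^2}\leq
\pi\langle\rho^2\rangle\leq\frac{\pi\Theta^{1/2}}{N^2}.$$
Let $L\geq1$, and suppose that
\begin{equation}\label{e:N}
\log(N^2/L)>\pi\Theta^{1/2}L.
\end{equation}
Then some $T\in[L,N^2]$ satisfies $A(T)^2\leq T/(LN^2)$. Write $T=Lr^2$, so
that $1\leq r\leq N$ and $A(T)\leq r/N$. The box
$Q=[0,r)^2\times[0,Lr^2)\times\R/\Z\subset D$ has volume $Lr^4$. The mean
of $e$ over $Q$ is at most $(2r+1)\langle\rho\rangle+r/N\leq Kr/N$, where
$K=3\Theta^{1/4}+1$.

\emph{Conclusion.}
Put $t=2Kr/(\sigma N)$, and choose $(p,\zeta)$ uniformly in $M_N\times Q$.
The probability that $p\zeta\in S$ is at least $\sigma$. The probability
that $|\varphi(p\zeta)-\varphi(p)|>t$ is at most $\sigma/2$. Hence, for
some $p$, the set $S\cap\{|\varphi-\varphi(p)|\leq t\}$ has volume at least
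$\sigma Lr^4/2$. By \eqref{e:dens},
$$\frac{\sigma Lr^4}{2(14N)^4}\leq\Theta\Bigl(\frac{8Kr}{\sigma N}\Bigr)^4.$$
This bounds $L$ by a number $L_0$ which depends only on $\Theta$. So
\eqref{e:N} fails for $L=L_0+1$, and $N$ is bounded.\qed

\subsection{Proof of Theorem~\ref{i:th3}(2)}
We use warped products of the type introduced by G.~Wei \cite{we88} (see
also \cite{pw22}). The warping of the two horizontal directions will be
kept bounded. Put $\beta=1-2\tau\in(1/2,1)$ and $k=n-4$. On
$\R^{k+1}\times\Hei$, consider the metric
$$g=dr^2+f^2g_{S^k}+h^2(dx^2+dy^2)+w^2(dz-x\,dy)^2,$$
where, with $s=1+r^2$ and $\Lambda=1+\log s$,
$$f=rs^{-1/4},\qquad
h=\exp\Bigl(\frac{\Lambda^{1-2\beta}}{2\beta-1}\Bigr),\qquad
w=s^{-1/2}\Lambda^{-\beta}.$$
It is smooth and complete, and $\Hei$ acts on it by isometries.

\emph{Curvature.}
The metric is also invariant under $\mathrm O(k+1)$ and under the maps
which send $(x,y,z)$ to $(-x,y,-z)$ and to $(x,-y,-z)$. So its Ricci tensor
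is diagonal. In the radial, spherical, horizontal and central directions,
the eigenvalues are respectively
\begin{gather*}
-k\frac{f''}f-2\frac{h''}h-\frac{w''}w,\\
-\frac{f''}f+(k-1)\frac{1-f'^2}{f^2}
-\frac{f'}f\Bigl(2\frac{h'}h+\frac{w'}w\Bigr),\\
-\frac{w^2}{2h^4}-\frac{h''}h
-\frac{h'}h\Bigl(k\frac{f'}f+\frac{h'}h+\frac{w'}w\Bigr),\\
\frac{w^2}{2h^4}-\frac{w''}w
-\frac{w'}w\Bigl(k\frac{f'}f+2\frac{h'}h\Bigr).
\end{gather*}
We have $0<f'\leq1$, $h\geq1$, $w^2\leq1/s$, and
$$\frac{f'}f\geq\frac1{2r},\quad
-\frac{f''}f=\frac{6+r^2}{4s^2}\geq\frac1{4s},\quad
\frac{h'}h=-2rw^2,\quad
\frac{w'}w=-\frac rs\Bigl(1+\frac{2\beta}\Lambda\Bigr).$$
It follows that $|h''/h|$, $(h'/h)^2$ and $|h'w'/(hw)|$ are at most
$C_0w^2$, and that $|w''/w|\leq C_0/s$, for an absolute constant $C_0$. The
four eigenvalues are therefore at least
$$\frac{k/4-3C_0}s,\qquad\frac1{4s},\qquad(k-1-3C_0)w^2,\qquad
\frac{k/2-3C_0}s.$$
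So $\Ric>0$ as soon as $k$ exceeds an absolute constant.

\emph{Distances.}
From now on, constants may depend on $\beta$. Identify $\Hei$ with
$\{r=0\}$. The distance $l(z)$ from $p\in\Hei$ to $p\,\mathbf c_z$ does not
depend on $p$, and $l(z)\leq z$ for $z\geq0$. Along a curve of length $l$
starting from the origin, we have $r\leq l$, $|x|\leq l$,
$\int|dy|\leq l$ and $\int|dz-x\,dy|\leq l/w(l)$. Hence
$z\leq l(z)^2+l(z)/w(l(z))$, which gives
\begin{equation}\label{e:dist}
l(z)^2\geq\frac{cz}{(\log z)^\beta}\qquad\text{for }z\geq2.
\end{equation}
The fields $E_1$ and $E_2$ have length $h(0)$ on $\Hei$. So
$\delta_N([-3,3]^3)\subset B(0,R)$ for $N=cR$.

\emph{Distortion.}
Let $\Phi$ map $B(0,R)$ to a Hilbert space, with $\Phi(0)=0$ and
$$d(p,p')/K\leq\|\Phi(p)-\Phi(p')\|\leq d(p,p').$$
Fix a smooth function $\chi$ supported in $(-3,3)^3$ and equal to $1$ on
$[-2,2]^3$. Define $u=(\chi\circ\delta_N^{-1})\Phi$ on $\Hei$. Since
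$|E_i(\chi\circ\delta_N^{-1})|\leq C/N$ and $\|\Phi\|\leq CN$, the maps
$E_iu$ are bounded by $C$. Their supports have volume at most $CN^4$. For
$p\in\delta_N([-1,1]^3)$ and $0\leq z\leq N^2$, we have
$\|u(p\,\mathbf c_z)-u(p)\|\geq l(z)/K$. Lemma~\ref{e:vert} and
\eqref{e:dist} now give
$$\frac{N^4}{K^2}\int_2^{N^2}\frac{dz}{z(\log z)^\beta}\leq CN^4.$$
Hence $K\geq c(\log R)^{(1-\beta)/2}=c(\log R)^\tau$ for large $R$.\qed

\end{document}
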